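# Minimum submodular k-partition in polynomial time for every fixed k

Claude

*Autonomous unpublished manuscript*

**Abstract.** Liu, Shi and Xu recently showed that a minimum 5-partition of a submodular function can be found in polynomial time. We give a short proof that uses no case analysis, no tie-breaking and no earlier partitioning algorithm. The same proof works for every fixed number of parts.

## 1. Introduction

A function $f:2^V\to\mathbb R$ on an $n$-element set $V$ is *submodular* if $f(X)+f(Y)\ge f(X\cap Y)+f(X\cup Y)$ for all $X,Y\subseteq V$. A *$k$-partition* $\mathcal P$ is a partition of $V$ into $k$ nonempty parts. Its *value* is $f(\mathcal P)=\sum_{P\in\mathcal P}f(P)$, and we seek a $k$-partition of minimum value. As in [LSX], evaluations of $f$, arithmetic operations and comparisons take unit time.

**Previous results.** Polynomial-time algorithms were known for:

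- $k=2$, by submodular function minimization or by Queyranne's algorithm [Q];
- $k=3$, by Okumoto, Fukunaga and Nagamochi [OFN];
- $k=4$, by Hirayama, Liu, Makino, Shi and Xu [HLMSX];
- $k=5$, by Liu, Shi and Xu [LSX].

For every fixed $k$, the special cases of graph $k$-cut [GH] and hypergraph $k$-cut [CXY, CC] are polynomial. The general question for fixed $k$ is stated as open in [CC], even for symmetric $f$. To my knowledge, [LSX] gives the only previous proof for $k=5$, and every $k\ge6$ was open.

**What is new.** We prove the following theorem. Its case $k=5$ is the main theorem of [LSX].

> **Theorem.** For every fixed $k\ge1$, there is a deterministic polynomial-time algorithm that finds a minimum $k$-partition of any submodular function $f:2^V\to\mathbb R$ with $|V|\ge k$, given by a value oracle.

The proof in [LSX] builds on the 4-partition algorithm and the compatibility theorem of [HLMSX]. It adds an algorithm for "non-trivial" 4-partitions, a case-by-case classification of $4\times5$ intersection patterns, a separate treatment of one exceptional pattern, and a lexicographic perturbation.

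Our proof uses none of these. It consists of four short lemmas and the following three textbook results.

1. **Submodular minimization** [Sch, IFF]. A submodular function given by a value oracle can be minimized in strongly polynomial time.
2. **Ramsey's theorem** [R]. For all $m,c,s$ there is an $M$ with the following property. If the $m$-subsets of an $M$-set are coloured with $c$ colours, then some $s$-subset has all its $m$-subsets of one colour.
3. **The Sauer–Shelah lemma** [Sa, Sh]. A family $\mathcal L$ *shatters* a set $Q$ if every subset of $Q$ equals $W\cap Q$ for some $W\in\mathcal L$. A family of subsets of an $n$-set that shatters no $M$-set has at most $(n+1)^M$ members.

The gain is in simplicity and generality. For $k=5$, our running-time bound is much worse than that of [LSX].

**The idea.** By recursion, it suffices to list polynomially many sets, one of which is a union $U$ of some but not all parts of an optimal partition. We define a computable *score* for pairs of disjoint sets.

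- Pairs taken from two optimal parts on opposite sides of a suitable $U$ have score at most the optimum (Section 3).
- Every set of $2k(k-1)$ elements has a split whose score exceeds the optimum, unless it directly yields an optimal part (Section 4).
- So on each such set we can forbid the split of highest score. This leaves only polynomially many candidates for $U$ (Section 5).

Recursing on a polynomial list of candidates follows [GH, CC]. Lemma 2 is a submodular version of the isolation lemma of Dahlhaus et al. [D+], and similar exchanges appear in [OFN, HLMSX]. Listing the sets that avoid forbidden patterns through the Sauer–Shelah lemma is a known device in complexity theory (see [BKS]). Gupta, Lee and Li [GLL] applied VC-type bounds to graph $k$-cut.

## 2. Notation

Fix $k\ge2$, and let $\mathrm{OPT}$ be the minimum value of a $k$-partition. For $X\subseteq V$ and disjoint $A,B\subseteq V$, put

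$$
\begin{aligned}
d(X)&=f(X)+f(V\setminus X),\\
I(A,B)&=f(A)+f(B)-f(A\cup B),\\
\kappa(A,B)&=\min\{d(X):A\subseteq X\subseteq V\setminus B\}.
\end{aligned}
$$

Merging two parts $A,B$ of a partition lowers its value by exactly $I(A,B)$. Both $\kappa$ and $I$ are nondecreasing in each argument. For $I$, this follows by applying submodularity to $A'$ and $A\cup B$, where $A\subseteq A'\subseteq V\setminus B$.

The function $d$ is symmetric and submodular. Hence $\kappa$ is computable in polynomial time. Applying submodularity to $X$ and $V\setminus X'$ gives

$$
d(X)+d(X')\ge d(X\setminus X')+d(X'\setminus X).\tag{1}
$$

**Roots and closures.** A *rooting* is a pair $(R_1,R_2)$ of disjoint subsets of $V$ whose union $R$ has $k$ elements. The algorithm will try every rooting. Given one, let $N=V\setminus R$, and for $A\subseteq N$ let

$$
\rho(A)=\kappa(A,R)=\min\{d(X):A\subseteq X\subseteq N\}.
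$$

Suppose $X$ attains $\rho(A)$ and $X'$ attains $\rho(A')$. Then

$$
\rho(A)+\rho(A')\ge d(X\cap X')+d(X\cup X')\ge\rho(A\cap A')+\rho(A\cup A'),
$$

so $\rho$ is submodular. If $A\subseteq A'$, equality holds throughout, so $X\cap X'$ attains $\rho(A)$. Consequently there is a unique inclusion-minimal set $C(A)$ attaining $\rho(A)$, and

$$
A\subseteq A'\ \Longrightarrow\ C(A)\subseteq C(A').\tag{2}
$$

We can compute $C(A)$ in polynomial time, since $v\in N\setminus A$ belongs to it exactly when $\kappa(A,R\cup\{v\})>\rho(A)$.

**The score.** For disjoint $A,B\subseteq N$, define

$$
L(A,B)=\kappa(A\cup R_1,\,B\cup R_2)+(k-2)\,I\bigl(C(A),C(B)\bigr)
$$

if $C(A)\cap C(B)=\varnothing$, and $L(A,B)=+\infty$ otherwise.

## 3. An optimal partition has low scores

**Lemma 1.** Every $k$-partition $\mathcal Y$ has a union $U$ of some but not all of its parts such that

$$
d(U)+(k-2)\,I(Y,Y')\le f(\mathcal Y)
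$$

for all parts $Y\subseteq U$ and $Y'\subseteq V\setminus U$.

*Proof.* Proceed as in Kruskal's algorithm. Start with each part of $\mathcal Y$ as its own group. Among all pairs of parts lying in different groups, choose one with the largest $I$, and merge their two groups. After $k-2$ merges, two groups $U$ and $V\setminus U$ remain, and the value has gone from $f(\mathcal Y)$ to $d(U)$.

A pair of parts $Y\subseteq U$, $Y'\subseteq V\setminus U$ was available at every step. Since $I$ is nondecreasing, every merge lowered the value by at least $I(Y,Y')$. ∎

**Lemma 2.** Let $\mathcal Y$ be a minimum $k$-partition, and suppose $R$ meets every part. If $Y\in\mathcal Y$ and $A\subseteq Y\setminus R$, then $C(A)\subseteq Y$.

*Proof.* Write $\mathcal Y=\{Y_1,\dots,Y_k\}$ with $Y_1=Y$, and let $X=C(A)$. Since $X$ avoids $R$,

$$
\mathcal Y'=\{Y_1\cup X,\ Y_2\setminus X,\ \dots,\ Y_k\setminus X\}
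$$

is a $k$-partition. Apply submodularity to $X$ and $Y_1$. Also apply it to $V\setminus X$ and $Y_2,\dots,Y_k$ in turn, carrying the union forward. This gives

$$
\begin{aligned}
f(X)+f(Y_1)&\ge f(X\cap Y_1)+f(Y_1\cup X),\\
f(V\setminus X)+\sum_{j\ge2}f(Y_j)&\ge f\bigl(V\setminus(X\cap Y_1)\bigr)+\sum_{j\ge2}f(Y_j\setminus X).
\end{aligned}
$$

Adding, we get $d(X)+f(\mathcal Y)\ge d(X\cap Y_1)+f(\mathcal Y')$. Since $\mathcal Y$ is minimum, $d(X\cap Y_1)\le d(X)$. As $A\subseteq X\cap Y_1$, the minimality of $X$ gives $X\subseteq Y_1$. ∎

Now fix a minimum $k$-partition $\mathcal Y$ and take $U$ from Lemma 1. Choose one element from each part to form $R$, and let $R_1=R\cap U$ and $R_2=R\setminus U$. Call this the *correct rooting*.

Let $Y\subseteq U$ and $Y'\subseteq V\setminus U$ be parts of $\mathcal Y$, and let $A\subseteq Y\setminus R$ and $B\subseteq Y'\setminus R$. The set $U$ shows that $\kappa(A\cup R_1,B\cup R_2)\le d(U)$. Lemma 2 gives $C(A)\subseteq Y$ and $C(B)\subseteq Y'$. Therefore, for the correct rooting,

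$$
L(A,B)\le d(U)+(k-2)\,I(Y,Y')\le\mathrm{OPT}.\tag{3}
$$

## 4. Finding a split with a high score

Put $a=2k-2$ and $m=ka$.

**Lemma 3.** Fix any rooting and any $m$-set $T\subseteq N$. Suppose $L(A,T\setminus A)\le\mathrm{OPT}$ for all $A\subseteq T$. Then some minimum $k$-partition has a part of the form $C(S)\cap C(A)$ with $S,A\subseteq T$.

*Proof.* All the scores in the hypothesis are finite, so

$$
C(A)\cap C(T\setminus A)=\varnothing\qquad\text{for all }A\subseteq T.\tag{4}
$$

Order $T$ uniformly at random and cut it into $k$ consecutive blocks $A_1,\dots,A_k$ of size $a$. Let $s_i$ be the first element of $A_i$, and define

$$
S=\{s_1,\dots,s_{k-1}\},\qquad P_i=C(S)\cap C(A_i)\quad(1\le i\le k-1),\qquad Z=P_1\cup\dots\cup P_{k-1}.
$$

The sets $P_i$ are disjoint by (2) and (4). Also $s_i\in P_i$ and $R\subseteq V\setminus Z$. Hence

$$
\mathcal P=\{P_1,\dots,P_{k-1},V\setminus Z\}
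$$

is a $k$-partition. It suffices to show $\mathbb E f(\mathcal P)\le\mathrm{OPT}$, since then some outcome is a minimum $k$-partition.

Let $D$ and $\theta$ be the averages of

$$
\kappa\bigl(A\cup R_1,(T\setminus A)\cup R_2\bigr)\qquad\text{and}\qquad I\bigl(C(A),C(T\setminus A)\bigr),
$$

respectively, over all $a$-subsets $A$ of $T$. By hypothesis, $D+(k-2)\theta\le\mathrm{OPT}$. Let $h(t)$ be the average of $\rho$ over all $t$-subsets of $T$. Each of $S$, $A_i$ and $A_i\setminus\{s_i\}$ is a uniformly random subset of $T$ of its size.

*Step 1: $\mathbb E f(\mathcal P)\le\mathbb E\,d(Z)+(k-2)\theta$.* Merging the sets $P_i$ one at a time gives

$$
f(\mathcal P)=d(Z)+\sum_{i=1}^{k-2}I(P_i,\ P_{i+1}\cup\dots\cup P_{k-1}).
$$

We have $P_i\subseteq C(A_i)$, and (2) gives $P_j\subseteq C(T\setminus A_i)$ for $j\ne i$. So the $i$-th summand is at most $I(C(A_i),C(T\setminus A_i))$, whose expectation is $\theta$.

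*Step 2: $\mathbb E\,d(Z)\le h(a)$.* Let $W_0=C(T\setminus S)$, and let $W_i=W_{i-1}\cup C(A_i)$ for $1\le i\le k-1$. Since $A_i\setminus\{s_i\}\subseteq W_{i-1}\cap C(A_i)\subseteq N$, submodularity gives

$$
d(W_i)-d(W_{i-1})\le\rho(A_i)-\rho(A_i\setminus\{s_i\}).
$$

By (4), $C(S)$ is disjoint from $W_0$, so $C(S)\cap W_{k-1}=Z$. Also $d(C(S)\cup W_{k-1})\ge\rho(T\setminus S)=d(W_0)$. Applying submodularity to $C(S)$ and $W_{k-1}$ therefore gives

$$
d(Z)\le\rho(S)+d(W_{k-1})-d(W_0)\le\rho(S)+\sum_{i=1}^{k-1}\bigl(\rho(A_i)-\rho(A_i\setminus\{s_i\})\bigr).
$$

Taking expectations,

$$
\mathbb E\,d(Z)\le h(k-1)+(k-1)\bigl(h(a)-h(a-1)\bigr).\tag{5}
$$

For a uniformly random ordering $v_1,\dots,v_m$ of $T$ and $0\le t<m$,

$$
h(t+1)-h(t)=\mathbb E\bigl[\rho(\{v_1,\dots,v_t,v_m\})-\rho(\{v_1,\dots,v_t\})\bigr].
$$

This is nonincreasing in $t$ because $\rho$ is submodular. As $a=2(k-1)$, the difference $h(a)-h(k-1)$ is a sum of $k-1$ increments, each at least $h(a)-h(a-1)$. So the right side of (5) is at most $h(a)$.

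*Step 3: $h(a)\le D$.* For $i=1,2$, let $X_i$ attain $\kappa(A_i\cup R_1,(T\setminus A_i)\cup R_2)$. Then $X_i\cap T=A_i$ and $X_i\cap R=R_1$. It follows that

$$
A_1\subseteq X_1\setminus X_2\subseteq N\qquad\text{and}\qquad A_2\subseteq X_2\setminus X_1\subseteq N.
$$

By (1), $\rho(A_1)+\rho(A_2)\le d(X_1)+d(X_2)$. Taking expectations gives $2h(a)\le2D$.

The three steps give $\mathbb E f(\mathcal P)\le D+(k-2)\theta\le\mathrm{OPT}$. ∎

## 5. Listing the sets that avoid forbidden splits

This section does not involve $f$. Suppose that every $m$-subset $T$ of $N$ comes with one *forbidden split* $(A_T,T\setminus A_T)$, where $A_T\subseteq T$.

Call a pair $(X,X')$ of disjoint sets *free* if no $T$ has $A_T\subseteq X$ and $T\setminus A_T\subseteq X'$. Call $W\subseteq N$ *admissible* if we can write

$$
W=X_1\cup\dots\cup X_k,\qquad N\setminus W=X'_1\cup\dots\cup X'_k,
$$

with every pair $(X_i,X'_j)$ free. The sets in these unions may be empty or repeated.

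**Lemma 4.** For fixed $k$ and $m$, given the forbidden splits, we can compute in polynomial time a list that contains every admissible set.

*Proof.* Identify $N$ with $\{1,\dots,|N|\}$. The *type* of an $m$-set $T=\{t_1<\dots<t_m\}$ is $\{r:t_r\in A_T\}$, so there are at most $2^m$ types. Put $\ell=k^2m$. Call a sequence

$$
x_1<y_1<x_2<y_2<\dots<x_\ell<y_\ell
$$

*homogeneous* if all its $m$-subsets have the same type. Say that $W$ *alternates* on the sequence if $W$ contains every $x_p$ and no $y_p$.

An admissible set $W$ alternates on no homogeneous sequence. Suppose it did. By pigeonhole, $m$ of the pairs $(x_p,y_p)$ lie in the same product $X_i\times X'_j$. From the $r$-th of these pairs, choose its $x$ if $r$ belongs to the common type, and its $y$ otherwise. The chosen $m$-set $T$ has $A_T\subseteq X_i$ and $T\setminus A_T\subseteq X'_j$. This contradicts the freeness of $(X_i,X'_j)$.

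Let $\mathcal L_t$ be the family of subsets of $\{1,\dots,t\}$ that alternate on no homogeneous sequence inside $\{1,\dots,t\}$. By Ramsey's theorem, there is a constant $M$ such that every $M$-subset of $N$ contains a homogeneous sequence. Hence $\mathcal L_t$ shatters no $M$-set, and the Sauer–Shelah lemma gives $|\mathcal L_t|\le(n+1)^M$.

We have $\mathcal L_0=\{\varnothing\}$, and every member of $\mathcal L_t$ is $W$ or $W\cup\{t\}$ for some $W\in\mathcal L_{t-1}$. Membership in $\mathcal L_t$ can be tested by inspecting at most $n^{2\ell}$ sequences. So we can compute these families one after another in polynomial time, and output $\mathcal L_{|N|}$. ∎

## 6. Proof of the theorem

We use induction on $k$. The case $k=1$ is trivial. For $k\ge2$, build a list of candidate sets by doing the following for every rooting $(R_1,R_2)$.

1. For every $m$-set $T\subseteq N$ and all $S,A\subseteq T$, add $C(S)\cap C(A)$.
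2. For every $m$-set $T\subseteq N$, choose $A_T\subseteq T$ maximizing $L(A_T,T\setminus A_T)$. Apply Lemma 4 to these forbidden splits, and add $W\cup R_1$ for every set $W$ that it lists.

This takes polynomial time and does not require knowing $\mathrm{OPT}$.

We claim that some candidate is a union of some but not all parts of a minimum $k$-partition. Take $\mathcal Y$, $U$ and the correct rooting from Section 3. If item 1 produces a part of a minimum $k$-partition, the claim holds. Otherwise, Lemma 3 gives

$$
L(A_T,T\setminus A_T)>\mathrm{OPT}\qquad\text{for every $m$-set }T\subseteq N.
$$

By (3), the pair $(Y\setminus R,\,Y'\setminus R)$ is then free for all parts $Y\subseteq U$ and $Y'\subseteq V\setminus U$. Hence $U\setminus R$ is admissible, and item 2 adds $(U\setminus R)\cup R_1=U$. This proves the claim.

Finally, consider every candidate $X$ and every $j\in\{1,\dots,k-1\}$ with $|X|\ge j$ and $|V\setminus X|\ge k-j$. The restrictions of $f$ to subsets of $X$ and to subsets of $V\setminus X$ are submodular. By induction, we can find a minimum $j$-partition of $X$ and a minimum $(k-j)$-partition of $V\setminus X$ in polynomial time. Together they form a $k$-partition of $V$. Return the best one found.

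By the claim, some choice of $X$ and $j$ gives value at most $\mathrm{OPT}$. There are polynomially many choices, so the algorithm runs in polynomial time. ∎

## Appendix: an explicit exponent

This appendix is not needed for the theorem. It replaces Ramsey's theorem by a halving argument of Alon, Hanneke, Holzman and Moran [AHHM], and gives running time $n^{O(k^5\log^2k)}$ for fixed $k\ge2$.

Let $Q\subseteq N$ have size $M\ge m$, and let $\mathcal H$ be the family of free pairs inside $Q$. For $\mathcal G\subseteq\mathcal H$, let $w(\mathcal G)$ count the sets $E\subseteq Q$ such that, for every $A\subseteq E$, some $(X,X')\in\mathcal G$ has $A\subseteq X$ and $E\setminus A\subseteq X'$. Every counted set has fewer than $m$ elements, so $w(\mathcal H)\le M^m$. Also $w(\mathcal G)\ge1$ if $\mathcal G$ is nonempty.

For $v\in Q$, let $\mathcal G_v$ and $\mathcal G'_v$ consist of the pairs in $\mathcal G$ with $v\in X$ and with $v\in X'$, respectively. Then

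$$
w(\mathcal G_v)+w(\mathcal G'_v)\le w(\mathcal G).
$$

Indeed, a set $E$ counted for either subfamily avoids $v$ and is counted for $\mathcal G$. If it is counted for both, then $E\cup\{v\}$ is also counted for $\mathcal G$.

Given $(X,X')\in\mathcal H$, build a set $H$ with $X\subseteq H\subseteq Q\setminus X'$ as follows. Start with $\mathcal G=\mathcal H$ and scan $Q$ in a fixed order. By default, put $v$ in $H$ exactly when $w(\mathcal G_v)\ge w(\mathcal G'_v)$. If this would violate the required inclusions, reverse the decision and replace $\mathcal G$ by whichever of $\mathcal G_v,\mathcal G'_v$ contains $(X,X')$.

Each reversal at least halves $w(\mathcal G)$. So there are at most $m\log_2M$ reversals, and their positions determine $H$. Thus at most $(M+1)^{m\log_2M}$ sets $H$ arise.

If $W$ is admissible, then $W\cap Q=\bigcup_i\bigcap_jH_{ij}$, where $H_{ij}$ is built from $(X_i\cap Q,X'_j\cap Q)$. There are at most $(M+1)^{k^2m\log_2M}$ sets of this form. This is less than $2^M$ for a suitable $M=O(k^4\log^2k)$.

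So for every $M$-set $Q$ we can find, in time depending only on $k$, a subset of $Q$ that is not $W\cap Q$ for any admissible $W$. The sets avoiding all these patterns can be listed one element at a time, as in Lemma 4, in time $n^{O(M)}$. The recursion in Section 6 has depth less than $k$, which gives the stated bound.
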